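\documentclass{article}
\usepackage[letterpaper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\title{Cycle factors with $O(n/d)$ cycles in regular digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $f(n,d)$, the least number of directed cycles that suffices to partition the vertices of every $d$-regular digraph on $n$ vertices. We prove that $f(n,d)=\Theta(n/d)$, removing a factor of $\log d$ from the upper bound of Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser. It follows that the directed analogue of the Magnant--Martin conjecture holds up to a constant factor, and that every regular graph of even degree $d$ has a 2-factor with $O(n/d)$ components. The proof adapts the permanent method, used by Krivelevich and by Byrne and Tait to count Hamilton cycles in pseudorandom graphs, to digraphs about which nothing is assumed except regularity.
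\end{abstract}

\section{Introduction}

A \emph{cycle factor} of a digraph is a collection of vertex-disjoint directed cycles covering all the vertices. Our digraphs have no loops or parallel arcs, but they may contain \emph{digons}, that is, directed cycles of length two. A digraph is \emph{$d$-regular} if all in-degrees and out-degrees equal $d$. For $n>d\ge1$, let $f(n,d)$ be the least integer such that every $d$-regular digraph on $n$ vertices has a cycle factor with at most $f(n,d)$ cycles. Such a digraph can have $\lfloor n/(d+1)\rfloor$ components, so
\[
f(n,d)\ge\left\lfloor\frac{n}{d+1}\right\rfloor .
\]
The problem is to decide whether the number of cycles ever needs to be much larger than this.

The corresponding problem for paths in graphs was posed by Magnant and Martin \cite{MM}, who conjectured that the vertices of a $d$-regular graph can be partitioned into at most $n/(d+1)$ paths. Vishnoi \cite{V}, motivated by the traveling salesman problem, used permanents to find a cycle factor with $O(n/\sqrt{\log d})$ cycles. Feige, Ravi and Singh \cite{FRS} showed that $O(n/\sqrt d)$ paths suffice, and Feige and Fuchs \cite{FF} conjectured that $O(n/d)$ do. Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser \cite{C2} proved the latter conjecture, with $2n/(d+1)$ paths. Their argument uses rotations that reverse a segment of a path, so it does not apply to digraphs, and it produces paths rather than cycles.

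For cycles, the sharp bound $n/(d+1)$ is known when $n$ is large and $d$ is linear in $n$. This is due to Gruslys and Letzter \cite{GL} for graphs and to Lo, Patel and Y\i ld\i z \cite{LPY} for digraphs. For general $d$, the best bound we know of is the following. This remains so if one asks only for directed paths, or only for cycles in undirected graphs.

\begin{theorem}[Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser \cite{C1}]\label{previous}
For $d\ge2$, a uniformly random cycle factor of a $d$-regular digraph on $n$ vertices has $O(n\log d/d)$ cycles in expectation. In particular $f(n,d)=O(n\log d/d)$.
\end{theorem}

The logarithm cannot be removed from the first statement, as a disjoint union of complete digraphs shows. We remove it from the second, which determines the order of $f(n,d)$ for all $n$ and $d$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that every $d$-regular digraph on $n$ vertices has a cycle factor with at most $Cn/d$ cycles.
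\end{theorem}

\begin{corollary}\label{applications}
With $C$ as in Theorem \ref{main}, the following hold for every positive integer $d$.
\begin{itemize}
\item[(a)] The vertices of a $d$-regular digraph on $n$ vertices can be partitioned into at most $Cn/d$ directed paths.
\item[(b)] The vertices of a $d$-regular graph on $n$ vertices can be partitioned into at most $Cn/d$ cycles and edges. If $d$ is even, the graph has a 2-factor with at most $2Cn/d$ components.
\item[(c)] If an $n\times n$ doubly stochastic matrix has zero diagonal and all entries at most $1/d$, then its support contains a permutation with at most $Cn/d$ cycles.
\end{itemize}
\end{corollary}

Our constant is large. We do not prove the Magnant--Martin conjecture itself, and for paths in undirected graphs the bound of \cite{C2} is better than ours.

Our starting point is the method by which Krivelevich \cite{K} counted Hamilton cycles in pseudorandom graphs, and which Byrne and Tait \cite{BT} extended to irregular and bipartite graphs. There the theorems of Br\'egman and of Egorychev and Falikman pin down the permanent of the adjacency matrix, one deduces that most factors have few cycles, and the cycles are then joined by a small number of edge replacements. In \cite{K,BT} these replacements are supplied by a spectral gap, which we do not have. Instead we use the two permanent bounds a second time. They are so close that a random cycle factor must locally resemble a random walk, whatever the digraph. This leads to a dichotomy. If the arcs of a cycle lie in many alternating 4-cycles, then the cycle can usually be joined to another one. If they do not, then closing the cycle costs $\Omega(\log d)$ in entropy, and the gap between the permanent bounds pays for only $O(n/d)$ such cycles.

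Several other ingredients are borrowed. Exposing the factor in a random order comes from Radhakrishnan's proof of Br\'egman's theorem \cite{R}, and using this exposure to count cycles is the idea behind Theorem \ref{previous}. Joining two cycles along an alternating 4-cycle is Karp's patching operation \cite{Karp}, and the move in Section \ref{long section} is a directed form of P\'osa's rotation \cite{P}.

We use the following notation for a $d$-regular digraph $D$ on a set $V$ of $n$ vertices. We write $u\to v$ if $(u,v)$ is an arc, $N^+(u)$ and $N^-(u)$ for the out- and in-neighborhoods of $u$, and $A$ for the adjacency matrix. We put $P=A/d$. A cycle factor is identified with a permutation $\pi$ of $V$ such that $u\to\pi(u)$ for all $u$. Its arcs are $e_u=(u,\pi(u))$ and its number of cycles is $c(\pi)$. Logarithms are natural, implicit constants are absolute, and
\[
\Gamma:=\frac{n\log d}{d},\qquad \varepsilon(\ell):=\sqrt{\frac{\ell\log d}{d}} .
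\]
An arc $(x,y)$ is a \emph{partner} of an ordered pair $(v,w)$ if $v\to y$ and $x\to w$. This relation is symmetric on arcs. We let $q(v,w)\in[0,1]$ be the number of partners of $(v,w)$ divided by $d^2$, and we let $r(v,w)$ be the number of its partners that are arcs of $\pi$. The tail of any partner lies in $N^-(w)$, so $r(v,w)\le d$. If partners $(v,w)$ and $(x,y)$ lie on different cycles of a factor, then replacing them by $(v,y)$ and $(x,w)$ merges these two cycles. We call this a \emph{switch}.

Section \ref{tools section} contains the permanent estimates and the comparison between a random factor and a random walk. In Section \ref{cycles section} we analyze the cycles of a random factor. Theorem \ref{main} and Corollary \ref{applications} are proved in Section \ref{main section}, and Section \ref{conclusion section} contains some remarks.

\section{Tools}\label{tools section}

\subsection{Permanent estimates}

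The number of cycle factors of $D$ is $\per A$. We use the following two classical bounds.

\begin{lemma}[Br\'egman \cite{B}]\label{bregman}
A square $\{0,1\}$-matrix of order $m$ with at most $d$ ones in each row has permanent at most $(d!)^{m/d}$.
\end{lemma}

\begin{lemma}[Egorychev \cite{E}, Falikman \cite{F}]\label{vdw}
A doubly stochastic matrix of order $n$ has permanent at least $n!/n^n$.
\end{lemma}

Since $n!\ge(n/e)^n$ and $d!\le e\sqrt d\,(d/e)^d$, for $d\ge8$ we obtain
\begin{equation}\label{sandwich}
e^{-\Gamma}(d!)^{n/d}\le\left(\frac de\right)^n\le\per A\le(d!)^{n/d}.
\end{equation}

\subsection{Removing digons}

We need a standard consequence of the integrality of network flows.

\begin{lemma}\label{integral}
If a square matrix has entries in $[0,1]$ and all row and column sums equal to an integer $k$, then its support contains the support of a $\{0,1\}$-matrix with all row and column sums equal to $k$.
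\end{lemma}

\begin{lemma}\label{digons}
Every $d$-regular digraph on $n$ vertices has a spanning $\lfloor d/2\rfloor$-regular subdigraph with fewer than $n$ digons.
\end{lemma}

\begin{proof}
Let $G$ be the simple graph whose edges are the digons. Decompose its edges into cycles and a forest, and choose a direction for each cycle. For each edge on one of these cycles, give weight $1$ to the arc in the chosen direction and weight $0$ to the opposite arc. Give weight $1/2$ to every other arc. The total weight leaving or entering any vertex is $d/2$. Multiply the weights by $\lfloor d/2\rfloor/(d/2)$ and apply Lemma \ref{integral}. Any digon in the resulting subdigraph is an edge of the forest.
\end{proof}

From now until the end of Section \ref{cycles section}, we assume that $d$ is larger than a suitable absolute constant, that $D$ is $d$-regular with fewer than $n$ digons, and that $\pi$ is a uniformly random cycle factor of $D$.

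\subsection{Exposing a random factor}\label{exposure section}

Give the vertices independent uniform times $t_u\in[0,1]$, independent of $\pi$, and reveal each arc $e_u$ at time $t_u$. At any moment the revealed arcs partition $V$ into cycles and paths, where a single vertex counts as a path. The last vertices of the paths are exactly the vertices whose arcs are still hidden.

Consider the moment just before $t_u$. Let $h_u$ be the first vertex of the path ending at $u$, so that $e_u$ closes a cycle if and only if $\pi(u)=h_u$. Let $S_u$ be the set of out-neighbors of $u$ which are not heads of revealed arcs, and let $a_u=|S_u|$. Let $\mu_u$ be the distribution of $\pi(u)$ conditional on the times and the arcs revealed so far. It is supported on $S_u$, and its relative entropy with respect to the uniform distribution on $S_u$ is
\[
\kappa_u:=\log a_u-H(\mu_u)\ge0 .
\]

A vertex $w\in N^+(u)\setminus\{\pi(u)\}$ lies in $S_u$ exactly when $\pi^{-1}(w)$ has a later time than $u$. Hence $a_u$ is uniform on $\{1,\dots,d\}$. The chain rule for entropy gives $\sum_u\E H(\mu_u)=\log\per A$, so \eqref{sandwich} implies
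\begin{equation}\label{budget}
\sum_u\E\kappa_u=\frac nd\log d!-\log\per A\le\Gamma .
\end{equation}
Given $t_u=1-p$, the variable $a_u-1$ is binomial with parameters $d-1$ and $p$, and therefore
\begin{equation}\label{moments}
\E[a_u^{-1}\mid t_u=1-p]\le\frac1{pd},\qquad \E[a_u^{-2}\mid t_u=1-p]\le\frac2{(pd)^2}.
\end{equation}

\begin{lemma}\label{closing}
For each $u$, let $B_u$ be an event determined by the times and the arcs revealed before $t_u$. Then for every $\theta>0$,
\[
\sum_u\PP\big(B_u\text{ and }\pi(u)=h_u\big)\le\frac1\theta\left(\Gamma+e^\theta\sum_u\E\frac{\one_{B_u}}{a_u}\right).
\]
\end{lemma}

\begin{proof}
By the variational formula for relative entropy, every function $g$ on $S_u$ satisfies
\[
\sum_{w\in S_u}\mu_u(w)g(w)\le\kappa_u+\log\Big(\frac1{a_u}\sum_{w\in S_u}e^{g(w)}\Big).
\]
For $g(w)=\theta\one_{B_u}\one_{w=h_u}$ the last term is at most $e^\theta\one_{B_u}/a_u$. Take expectations, sum over $u$, and use \eqref{budget}.
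\end{proof}

Taking $\theta=1$ and letting each $B_u$ be the certain event recovers Theorem \ref{previous}:
\begin{equation}\label{fewcycles}
\E c(\pi)=O(\Gamma).
\end{equation}

\subsection{Comparison with a random walk}

A \emph{pattern} is an oriented tree in which each edge is either a \emph{factor edge} or a \emph{free edge}, and no two factor edges have the same tail or the same head. Given $\pi$, we label the nodes $x$ of a pattern by random vertices $X_x\in V$ as follows. One node receives a uniformly random label, and the labeling is extended one edge at a time. Along a factor edge $xy$ we require $X_y=\pi(X_x)$. Along a free edge $xy$ we choose $X_y$ uniformly from $N^+(X_x)$, or $X_x$ uniformly from $N^-(X_y)$, according to which label is known. Since $P$ is doubly stochastic, the distribution of the labeling does not depend on the starting node.

\begin{lemma}\label{walk}
Let $T$ be a pattern with at most $\ell$ edges, where $2\le\ell\le d/2$. Let $xy$ be a factor edge such that the component of $T-xy$ containing $y$ has only free edges. Then making $xy$ free changes the distribution of the labeling, averaged over $\pi$, by $O(\varepsilon(\ell))$ in total variation.
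\end{lemma}

\begin{proof}
The labels beyond $y$ are generated from $X_y$ in the same way in both patterns and without reference to $\pi$, so we may assume that $y$ is a leaf. Start the labeling at $x$ and put $u=X_x$. Let $X'$ be the labeling of $T-y$, and let $Q$ be the set of labels of the tails of the factor edges other than $xy$.

We first bound $\PP(u\in Q)$. Let $z$ be one of these tails. Suppose that the path in $T$ from $x$ to $z$ contains a free edge. Given $\pi$, the transition matrix from $X_x$ to $X_z$ is then a product of doubly stochastic matrices, one of which is $P$ or $P^T$. Its entries are at most $1/d$, so $\PP(X_z=u)\le1/d$. Otherwise $X_z=\pi^{-i}(u)$ with $1\le i\le\ell$, and $X_z=u$ forces $u$ to lie on a cycle of length at most $\ell$. By \eqref{fewcycles},
\begin{equation}\label{collision}
\PP(u\in Q)\le\frac\ell d+\frac{\ell\,\E c(\pi)}n=O(\varepsilon(\ell)^2).
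\end{equation}

Let $g$ be any function of a labeling of $T$ with values in $[0,1]$. We must compare $\E g(X',\pi(u))$ with $\E g(X',w)$, where $w$ is uniform in $N^+(u)$. The vertex $u$ is uniform and independent of $\pi$, so by \eqref{budget} there is $p\in[1/(2\ell),1/\ell]$ with $\E[\kappa_u\mid t_u=1-p]\le2\varepsilon(\ell)^2$. Condition on $t_u=1-p$, and define
\[
Z=(1-p)^{-|Q|}\,\one[t_v<t_u\text{ for all }v\in Q].
\]
Then $0\le Z\le4$ and $\E[Z\mid\pi,X']=\one_{u\notin Q}$.

Encode the choice made along each free edge by an independent uniform index in $\{1,\dots,d\}$. The function $Zg(X',\cdot)$ is determined by $u$, these indices, the times, and the arcs revealed before $t_u$. Indeed, we can try to construct $X'$ from the revealed arcs alone, and if we ever need a hidden arc then $Z=0$. Conditional on all this information, $\pi(u)$ has distribution $\mu_u$. If $w'$ is uniform in $S_u$, then Pinsker's inequality and Jensen's inequality give
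\begin{equation}\label{pinsker}
\big|\E[Zg(X',\pi(u))]-\E[Zg(X',w')]\big|\le4\,\E\sqrt{\kappa_u/2}\le4\varepsilon(\ell).
\end{equation}

The first expectation in \eqref{pinsker} equals $\E[\one_{u\notin Q}\,g(X',\pi(u))]$. For the second, fix $\pi$ and $X'$ with $u\notin Q$ and condition on $Z\ne0$. The set $S_u$ then consists of $\pi(u)$ and a random subset of $N'=N^+(u)\setminus\pi(Q\cup\{u\})$, which contains each element independently with probability $p$. Here $|N'|\ge d-\ell$. Thus $w'=\pi(u)$ with probability at most $1/(p(d-\ell))\le4\ell/d$, and otherwise $w'$ is uniform in $N'$ by symmetry. The second expectation in \eqref{pinsker} is therefore $\E[\one_{u\notin Q}\,g(X',w)]+O(\ell/d)$. Together with \eqref{collision} this proves the lemma, since we may assume that $\varepsilon(\ell)\le1$.
\end{proof}

\begin{lemma}\label{partners}
Let $w$ be a uniformly random vertex independent of $\pi$, let $j$ be an integer with $|j|\le d/3$, and let $v=\pi^j(w)$.
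\begin{itemize}
\item[(a)] We have $\E\big[(r(v,w)/d-q(v,w))^2\big]=O(\varepsilon(|j|+4))$.
\item[(b)] If $j\ge0$ and $\rho>0$, then the probability that $v\to w$ and $q(v,w)\le\rho$ is at most $\rho^{1/4}+O(\varepsilon(j+4))$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take a path of $|j|$ factor edges whose ends are labeled $v$ and $w$. For $i=1,2$, add a free edge $x_iw$ and a factor edge $x_iy_i$. Identifying nodes with their labels, the quantity in (a) is the expectation of
\[
\big(\one_{v\to y_1}-q(v,w)\big)\big(\one_{v\to y_2}-q(v,w)\big).
\]
Apply Lemma \ref{walk} twice to make $x_1y_1$ and $x_2y_2$ free. Given $v$ and $w$, the two factors are then independent and have mean zero.

(b) For $j=0$ the event is impossible. For $j=1$, Lemma \ref{walk} lets us replace $(w,v)$ by a uniformly random arc, which lies in a digon with probability less than $2/d$.

Let $j\ge2$. Let $\Pi$ be the permutation matrix of $\pi$, and let $P_0$ be obtained from $P$ by keeping only the entries of arcs $e$ with $q(e)\le\rho$. After the last two edges of the path from $w$ to $v$ are made free, the probability in question is $\frac dn\E\tr(\Pi^{j-2}P^2P_0)$. H\"older's inequality for the Schatten norms gives
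\[
\tr(\Pi^{j-2}P^2P_0)\le\|P\|_2\|P\|_4\|P_0\|_4 .
\]
The singular values of $P$ are at most $1$, so $\|P\|_4^4\le\|P\|_2^2=n/d$. Also $(PP^TP)_{ab}=q(a,b)/d$, so
\[
\|P_0\|_4^4=\sum_{a,b}(P_0)_{ab}(P_0P_0^TP_0)_{ab}\le\frac{\rho n}d .
\]
Thus the trace is at most $\rho^{1/4}n/d$.
\end{proof}

\section{The cycles of a random factor}\label{cycles section}

Fix
\[
\gamma=\frac1{200},\qquad \lambda=d^{1-2\gamma}.
\]
A cycle is \emph{short} if its length is less than $\lambda$, and \emph{long} otherwise. The argument has three parts.
\begin{itemize}
\item While $\pi$ is exposed, we try to link each cycle that closes to a cycle that will close later. This fails for only $O(n/d)$ short cycles.
\item A counting argument shows that only $O(n/d)$ long cycles consist mostly of arcs with few partners in $D$.
\item A union of cycles with at most $d/2$ vertices typically cannot contain much more than half of the partners that its arcs have in $\pi$. This will allow us to switch the remaining long cycles.
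\end{itemize}

\subsection{Short cycles}

We add a rule to the exposure of Section \ref{exposure section}. Just before time $t_u$, call an arc \emph{eligible for $u$} if it is a partner of $(u,h_u)$, it lies on a revealed path other than the one ending at $u$, and it has not been reserved. If $e_u$ closes a cycle and some arc is eligible for $u$, then we \emph{reserve} the first such arc in a fixed ordering, and say that the cycle is \emph{linked} by $e_u$ and the reserved arc. In this case the reserved arc lies on a cycle of $\pi$ which closes later.

\begin{lemma}\label{short}
The expected number of short cycles of $\pi$ that are not linked is $O(n/d)$.
\end{lemma}

\begin{proof}
Set
\[
p_0=d^{\gamma-1},\qquad L=\lfloor d^{1-\gamma/2}\rfloor,\qquad \rho=d^{-\gamma/20}.
\]
By \eqref{fewcycles}, the expected number of short cycles that close after time $1-p_0$ is at most $\lambda p_0\,\E c(\pi)=O(n/d)$. Let $B_u$ be the event that $t_u\le1-p_0$, that $u\to h_u$, and that no arc is eligible for $u$. Every other unlinked cycle is closed by an arc $e_u$ for which $B_u$ holds.

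\begin{claim}\label{rare}
If $u$ is uniformly random and $p_0\le p\le1-\rho$, then $\PP(B_u\mid t_u=1-p)=O(\rho^{1/4})$.
\end{claim}

\begin{proof}
Let $Y_0$ be the set of vertices on cycles of $\pi$ of length at most $L$. By \eqref{fewcycles} we have $\E|Y_0|=O(nd^{-\gamma/2}\log d)$, so $\PP(u\in Y_0)=O(\rho)$. Let $J$ be the number of arcs on the revealed path ending at $u$. Given $\pi$ and $u\notin Y_0$, we have $J=j$ with probability $p(1-p)^j$ for $0\le j<L$, and $J\ge L$ with probability $(1-p)^L\le\exp(-d^{\gamma/2}/2)$. We discard the cases $u\in Y_0$ and $J\ge L$.

For fixed $j<L$, the vertex $h=\pi^{-j}(u)$ is uniform and independent of $\pi$. Consider the following events, none of which depends on the times.
\begin{itemize}
\item[(i)] We have $u\to h$ and $q(u,h)\le\rho$. By Lemma \ref{partners}(b), this has probability $O(\rho^{1/4})$.
\item[(ii)] We have $r(u,h)<(q(u,h)-\rho/2)d$. By Lemma \ref{partners}(a) and Markov's inequality, this has probability $O(\rho^{-2}d^{-\gamma/4}\sqrt{\log d})=O(\rho)$.
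\item[(iii)] The vertex $h$ has more than $\rho^2d/8$ in-neighbors in $Y_0$. This has probability at most $8\E|Y_0|/(\rho^2n)=O(\rho)$.
\end{itemize}
Summing over $j$ with weights $p(1-p)^j$, we may discard these events for $h=h_u$ at a total cost of $O(\rho^{1/4})$.

Now fix $\pi$, $u$ and $J=j$ such that none of the discarded events holds and $u\to h_u$. Then $r(u,h_u)\ge\rho d/2$. At least $\rho d/2-L-1\ge\rho d/3$ of these partners have their tails outside $\{u,\pi^{-1}(u),\dots,\pi^{-j-1}(u)\}$. They are revealed before $t_u$ independently, each with probability $1-p\ge\rho$. By Chebyshev's inequality, at least $\rho^2d/4$ of them are revealed, except with probability $O(1/(\rho^2d))=O(\rho)$. None of them lies on the path ending at $u$.

Let $Y_1$ be the set of tails of the arcs which, before time $1-p$, have been reserved or lie on a closed cycle of length greater than $L$. If $B_u$ holds, then each of the revealed partners above has its tail in $Y_0\cup Y_1$. These tails are in-neighbors of $h_u$. Since (iii) fails, $h_u$ has at least $\rho^2d/8$ in-neighbors in $Y_1$.

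It remains to bound the probability of this last event. At most $8|Y_1|/\rho^2$ vertices have so many in-neighbors in $Y_1$, and without any conditioning we have $\E|Y_1|\le\E c(\pi)+n(1-p)^L=O(\Gamma)$. Conditioning on $t_u=1-p$ affects the process before time $1-p$ in the same way as conditioning on $t_u\ge1-p$, which is an event of probability $p$. Moreover, distinct vertices with hidden arcs end paths with distinct first vertices. The probability is therefore at most
\[
\frac1{pn}\cdot\frac{8\,\E|Y_1|}{\rho^2}=O(\rho^{-2}d^{-\gamma}\log d)=O(\rho).\qedhere
\]
\end{proof}

For $p_0\le p\le1-\rho$ we combine Claim \ref{rare} with \eqref{moments} by the Cauchy--Schwarz inequality, and for $p>1-\rho$ we use \eqref{moments} alone. This gives
\[
\sum_u\E\frac{\one_{B_u}}{a_u}\le n\int_{p_0}^{1-\rho}\frac{O(\rho^{1/8})}{pd}\,dp+\frac{2\rho n}d=O(\rho^{1/8}\Gamma).
\]
Apply Lemma \ref{closing} with $\theta=\log\rho^{-1/8}=(\gamma/160)\log d$. The expected number of cycles closed by an arc $e_u$ for which $B_u$ holds is $O(\Gamma/\theta)=O(n/d)$.
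\end{proof}

\subsection{Long cycles whose arcs have few partners}\label{long section}

Call an arc $e$ \emph{thin} if $q(e)\le d^{-21\gamma}$. Call a cycle \emph{special} if its length is between $\lambda$ and $d/2$ and at least half of its arcs are thin. An arc $(v,h)$ of a cycle $K$ is \emph{cuttable} if it is thin and at most $4d^{1-5\gamma}$ vertices of $K$ send a thin arc to $h$.

\begin{lemma}\label{cuttable}
Every special cycle has at least $\lambda/4$ cuttable arcs.
\end{lemma}

\begin{proof}
Let $K$ be special. Let $M$ be the adjacency matrix of the thin arcs of $D$ with both ends in $V(K)$, and let $N$ be the number of these arcs. The largest singular value of $M$ is at least $N/|V(K)|\ge N/d$. Hence
\[
\frac{N^4}{d^4}\le\tr(MM^TMM^T)=\sum_{a,b}M_{ab}(MM^TM)_{ab}\le Nd^{2-21\gamma},
\]
and so $N\le d^{2-7\gamma}$. At most $d^{2-7\gamma}/(4d^{1-5\gamma})=\lambda/4$ vertices of $K$ receive more than $4d^{1-5\gamma}$ of these arcs. The cycle has at least $\lambda/2$ thin arcs, and their heads are distinct.
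\end{proof}

\begin{lemma}\label{special}
Let $k=\lceil4n/(\gamma d)\rceil$. The probability that $\pi$ has at least $4k$ special cycles is at most $1/d$.
\end{lemma}

\begin{proof}
For $0\le i\le k$, let $\mathcal F_i$ be the family of spanning subdigraphs of $D$ that consist of vertex-disjoint cycles and exactly $i$ paths, with at least $4k-2i$ of the cycles special. The probability we seek is $|\mathcal F_0|/\per A$.

Let $i<k$ and $F\in\mathcal F_i$. Call a vertex \emph{blocked} if it is the first vertex of a path of $F$, or if more than $16d/\lambda$ of its in-neighbors are last vertices of paths of $F$. At most $k+k\lambda/16\le k\lambda/8$ vertices are blocked. A \emph{move} consists of a cuttable arc $(v,h)$ of a special cycle $K$ of $F$, together with an unblocked vertex $w\in N^+(v)\setminus V(K)$. If $u$ is the predecessor of $w$ in $F$, the move produces
\[
F'=F-(v,h)-(u,w)+(v,w).
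\]
This destroys $K$ and at most one other cycle, so $F'\in\mathcal F_{i+1}$. One path of $F'$ starts at $h$, follows $K$ to $v$, and continues to $w$. The last vertices of the paths of $F'$ are those of $F$ together with $u$.

There are at least $2k$ special cycles in $F$, each with at most $d/2$ vertices, and each blocked vertex has $d$ in-neighbors. By Lemma \ref{cuttable}, the number of moves from $F$ is at least
\[
2k\cdot\frac\lambda4\cdot\frac d2-\frac{k\lambda}8\cdot d=\frac{kd^{2-2\gamma}}8 .
\]

Conversely, $F$ and the move are determined by $F'$ and the vertices $h,v,u$. There are at most $k$ choices for $h$, since it starts a path of $F'$. The vertex $v$ is among the first $4d^{1-5\gamma}$ vertices on this path that send a thin arc to $h$, and its successor is $w$. Finally $u$ is an in-neighbor of $w$ which ends a path of $F'$. Since $w$ was unblocked, there are at most $16d/\lambda+1\le17d^{2\gamma}$ such vertices. Thus each $F'$ arises from at most $68kd^{1-3\gamma}$ moves, and
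\[
|\mathcal F_k|\ge\left(\frac{d^{1+\gamma}}{544}\right)^k|\mathcal F_0| .
\]

To bound $|\mathcal F_k|$ from above, choose the sets of first and last vertices of the paths. The arcs then form a perfect matching in a submatrix of $A$ of order $n-k$. By Lemma \ref{bregman}, \eqref{sandwich} and the inequality $n/k\le d$,
\[
|\mathcal F_k|\le\binom nk^2(d!)^{(n-k)/d}\le\left(\frac{en}k\right)^{2k}\left(\frac ed\right)^k(d!)^{n/d}\le(e^3d)^ke^\Gamma\per A .
\]
For large $d$ we conclude that
\[
\frac{|\mathcal F_0|}{\per A}\le e^\Gamma\left(544e^3d^{-\gamma}\right)^k\le e^\Gamma d^{-\gamma k/2}\le e^{-\Gamma}\le\frac1d .\qedhere
\]
\end{proof}

\subsection{Partners between cycles}

The next lemma applies to all partitions at once, so the partition may be chosen after $\pi$ is known.

\begin{lemma}\label{outside}
There is a function $R=R(\pi)\ge0$ with $\E R=O(nd^{6/7})$ and the following property. Suppose that $V$ is partitioned into sets, each of which is a union of cycles of $\pi$. Let $W$ be the union of the parts with at most $d/2$ vertices, and let $s(x)$ be the number of partners of $e_x$ in $\pi$ that lie outside the part containing $x$. Then
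\[
\sum_{x\in W}q(e_x)\le\frac2d\Big(R+\sum_{x\in W}s(x)\Big).
\]
\end{lemma}

\begin{proof}
For arcs $e$ and $e'$, let $I(e,e')$ be $1$ if they are partners and $0$ otherwise. Let $m(e,z)$ be the probability that the second arc of a two-step random walk from $z$ is a partner of $e$. Any given arc is the second arc of this walk with probability at most $1/d^2$, so
\begin{equation}\label{twostep}
m(e,z)\le q(e).
\end{equation}
For $z\in V$, define vectors $\Delta(z),\overline\Delta(z)\in\mathbb R^V$ by
\[
\Delta(z)_x=I(e_x,e_{\pi(z)})-m(e_x,z),\qquad \overline\Delta(z)=\frac1b\sum_{i=0}^{b-1}\Delta(\pi^{2i}(z)),
\]
where $b=\lceil d^{1/3}\rceil$. Using the Euclidean norm, put
\[
R=\sum_x|r(e_x)-dq(e_x)|+\sqrt d\sum_z\|\overline\Delta(z)\| .
\]

We first check the stated property. Let $U$ be a part with $|U|\le d/2$, and let $x\in U$. Since $\pi(U)=U$, the number of partners of $e_x$ in $\pi$ that lie inside $U$ is $\sum_{z\in U}I(e_x,e_{\pi(z)})$. By \eqref{twostep} this is at most $\frac d2q(e_x)+\sum_{z\in U}\Delta(z)_x$. Therefore
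\begin{equation}\label{onevertex}
\frac d2q(e_x)\le s(x)+|r(e_x)-dq(e_x)|+\sum_{z\in U}\Delta(z)_x .
\end{equation}
Using $\pi(U)=U$ again, we have $\sum_{z\in U}\Delta(z)=\sum_{z\in U}\overline\Delta(z)$. By the Cauchy--Schwarz inequality,
\[
\sum_{x\in U}\sum_{z\in U}\Delta(z)_x\le\sqrt{|U|}\sum_{z\in U}\|\overline\Delta(z)\| .
\]
Summing \eqref{onevertex} over $x\in W$ proves the property.

We now estimate $\E R$. By Lemma \ref{partners}(a) with $j=-1$, the first sum in $R$ has expectation $O(nd^{3/4}\log^{1/4}d)$. For the second sum, let $z$ be uniformly random. Every arc has at most $d$ partners in $\pi$, so
\[
\|\Delta(z)\|^2\le\sum_x|\Delta(z)_x|\le2d .
\]
We claim that for $2\le j\le2b$,
\begin{equation}\label{orthogonal}
\E\langle\Delta(z),\Delta(\pi^j(z))\rangle=O(d\,\varepsilon(b)).
\end{equation}
The left side is the difference of the expectations of
\[
\sum_xI(e_x,e_{\pi(z)})\,\Delta(\pi^j(z))_x\qquad\text{and}\qquad\sum_xm(e_x,z)\,\Delta(\pi^j(z))_x .
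\]
We express each of them by a pattern, again identifying nodes with their labels. Begin with a path $z_0z_1\cdots z_{j+2}$ of factor edges. For the first sum, put $y_1=z_1$ and $y_2=z_2$. For the second, let $y_1,y_2$ be new nodes and add free edges $z_0y_1$ and $y_1y_2$. In both cases add a free edge $xy_2$ and a factor edge $xx'$. Every partner of $(y_1,y_2)$ has its tail in $N^-(y_2)$, so each of the two expectations is $d$ times the expectation of
\[
I\big((x,x'),(y_1,y_2)\big)\Big[I\big((x,x'),(z_{j+1},z_{j+2})\big)-m\big((x,x'),z_j\big)\Big]
\]
in the corresponding pattern. This is a function of the labels alone, bounded by $1$ in absolute value. Since $j\ge2$, Lemma \ref{walk} allows us to make first $z_{j+1}z_{j+2}$ and then $z_jz_{j+1}$ free, at a cost of $O(\varepsilon(b))$. The bracket then has mean zero conditional on all labels other than $z_{j+1}$ and $z_{j+2}$. This proves \eqref{orthogonal}.

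Each $\pi^{2i}(z)$ is uniform and independent of $\pi$, so expanding the square gives
\[
\E\|\overline\Delta(z)\|^2\le\frac{2d}b+O(d\,\varepsilon(b))=O(d^{2/3}\sqrt{\log d}).
\]
The second term of $R$ thus has expectation $O(nd^{5/6}\log^{1/4}d)=O(nd^{6/7})$.
\end{proof}

\section{Factors with few cycles}\label{main section}

\subsection{Regular digraphs}

We prove Theorem \ref{main}. Every regular digraph has a cycle factor, and any factor has at most $n$ cycles, so by increasing $C$ we may assume that $d$ is large. By Lemma \ref{digons} we may also assume that $D$ has fewer than $n$ digons, at the cost of replacing $d$ by $\lfloor d/2\rfloor$. Choose $\pi$ and the times at random, and link cycles as in Section \ref{cycles section}.

Each linked cycle comes with a pair of partners, namely its closing arc and a reserved arc. All these arcs are distinct, since no arc is reserved twice and a closing arc never lies on a revealed path. Each link leads to a cycle that closes later, so the links form a forest on the set of cycles of $\pi$. We may therefore perform the corresponding switches one after another, and each of them merges two different cycles. After this, as long as two surviving arcs of $\pi$ are partners and lie on different cycles of the current factor, we switch them. Let $\pi'$ be the final factor.

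Each cycle of $\pi'$ has as its vertex set a union of cycles of $\pi$. Apply Lemma \ref{outside} to this partition. At most $2c(\pi)$ arcs of $\pi$ were removed. If two arcs of $\pi$ in different parts are partners, then at least one of them was removed. Since an arc has at most $d$ partners in $\pi$, we get $\sum_xs(x)\le4dc(\pi)$. By Lemma \ref{outside} and \eqref{fewcycles},
\begin{equation}\label{light}
\E\sum_{x\in W}q(e_x)\le\frac{2\E R}d+8\E c(\pi)=O(nd^{-1/7}).
\end{equation}

Every cycle of $\pi'$ is of at least one of the following four types.
\begin{itemize}
\item[(1)] It has more than $d/2$ vertices. There are at most $2n/d$ such cycles.
\item[(2)] It is made up of short cycles of $\pi$. The last of these to close is not linked, so by Lemma \ref{short} the expected number of cycles of this type is $O(n/d)$.
\item[(3)] It lies in $W$ and includes the vertices of a long cycle of $\pi$ that is not special. This long cycle has at least $\lambda/2$ arcs that are not thin, so it contributes at least $\lambda d^{-21\gamma}/2=d^{1-23\gamma}/2$ to the sum in \eqref{light}. Since $23\gamma<1/7$, the expected number of cycles of this type is $O(n/d)$.
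\item[(4)] It includes the vertices of a special cycle of $\pi$. By Lemma \ref{special}, with probability at least $1-1/d$ there are $O(n/d)$ such cycles.
\end{itemize}
By Markov's inequality, with probability at least $3/4$ the number of cycles of types (2) and (3) is at most four times its expectation. Hence with probability at least $1/2$ we have $c(\pi')=O(n/d)$, which completes the proof. \qed

\subsection{Paths, graphs and matrices}

We deduce Corollary \ref{applications}. For (a), delete one arc from each cycle of the factor given by Theorem \ref{main}.

For the first statement of (b), replace each edge by a digon and apply Theorem \ref{main}. If $d$ is even, orient each component along an Euler tour instead. The resulting digraph is $(d/2)$-regular and has no digons, so its cycle factors are 2-factors of the graph.

For (c), multiply the matrix by $d$. By Lemma \ref{integral}, its support contains a $d$-regular digraph, to which Theorem \ref{main} applies. \qed

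\section{Concluding remarks}\label{conclusion section}

The proof of Theorem \ref{main} gives a randomized polynomial-time algorithm. Jerrum, Sinclair and Vigoda \cite{JSV} showed that a perfect matching of a bipartite graph can be sampled in polynomial time from a distribution within any fixed total variation distance of uniform. This provides $\pi$, and the remaining steps are greedy. The algorithm succeeds with constant probability and can be repeated.

In view of \cite{MM,GL,LPY}, it is natural to ask whether $f(n,d)=\lfloor n/(d+1)\rfloor$. This would imply the Magnant--Martin conjecture. We do not know even whether $f(n,d)\le(1+o(1))n/d$ as $d\to\infty$, and optimizing our constants would not show it. In Lemmas \ref{short} and \ref{special}, each exceptional cycle is charged a constant multiple of $\log d$ against the gap $\Gamma$ in \eqref{sandwich}, so these arguments cannot give $o(n/d)$ exceptional cycles. One way forward would be to find upper and lower bounds on $\per A$ that depend on $D$ and differ by a factor of only $e^{o(\Gamma)}$.

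\end{document}
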